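\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{Logarithmic Heat Conductivity of the Dyson Log-Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
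We couple each of the $N$ particles of a circular log-gas to its own heat bath.
Two baths have prescribed temperatures and the others are self-consistent.
We prove that the temperature profile is asymptotically piecewise linear, that
the steady state is locally a $\beta$-ensemble, and that Fourier's law holds
with the divergent conductivity $\frac14\log N$. The two prescribed
temperatures are arbitrary in the range $\beta>1$.
\end{abstract}

\section{Introduction}

A large system placed between a hot and a cold reservoir is expected to reach a
steady state which is locally in thermal equilibrium, and in which the heat
current is proportional to the temperature gradient. Deriving this picture
from a microscopic model is a basic problem of statistical mechanics
\cite{BLR}. In low dimensions, or with long-range forces, the conductivity may
diverge with the size of the system, and one also has to find the law of this
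divergence.

A standard formulation of the problem is due to Bolsterli, Rich and Visscher
\cite{BRV}. Every particle is attached to a heat bath. The boundary
temperatures are given, and the remaining ones are \emph{self-consistent}: they
are adjusted so that the inner baths supply no heat on average. For harmonic
crystals, Bonetto, Lebowitz and Lukkarinen \cite{BLL} proved local equilibrium
and Fourier's law, using that the steady state is Gaussian. For pinned
anharmonic crystals, Bonetto, Lebowitz, Lukkarinen and Olla \cite{BLLO}
constructed self-consistent profiles and bounded the conductivity from above in
linear response. They left open the boundedness and the shape of the profile
and the asymptotics of the current. Divergent conductivities have been computed
for harmonic systems with conservative noise, including a logarithmic
divergence in two dimensions \cite{BBO} and superdiffusion for long-range
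chains \cite{Su}. For anharmonic long-range chains the evidence is mostly
numerical, see \cite{XLC} for a review.

In this paper we solve the self-consistent heat conduction problem for the
log-gas, whose interaction is anharmonic, singular and of long range. The
dynamics is Dyson's Brownian motion \cite{Dy} on a circle of length $N$, with
one temperature for each particle:
\begin{equation}\label{sde}
 \rd x_j=\sum_{k\ne j}\frac\pi N\cot\frac{\pi(x_j-x_k)}N\,\rd t
 +\sqrt{2T_j}\,\rd B_j,\qquad j=1,\dots,N.
\end{equation}
If all $T_j$ equal $1/\beta$, the invariant measure is the circular
$\beta$-ensemble. Otherwise the process is not reversible and no formula for
its invariant measure is available. We show that the conductivity is
$(\frac14+o(1))\log N$ for any two boundary temperatures in $(0,1)$. We also
show that near the $j$-th particle the steady state has the gap statistics of
the $\beta$-ensemble with $\beta=1/T_j$. We are not aware of earlier results on
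the large $N$ behavior of this steady state. The argument has two parts.

\medskip\noindent
{\it Step 1. Rigidity for arbitrary temperatures.}
We show that $x_{j+r}-x_j-r$ is at most of order $\log^2(2+r)$, uniformly in
$N$, in $j$ and in the temperatures. No regularity of the profile may be
assumed, since the self-consistent profile is unknown. For constant
temperature, rigidity was proved in \cite{BEY} for $\beta$-ensembles, with an
optimal local law in \cite{BMP}, and by Huang and Landon \cite{HL} for the
dynamics. As in \cite{HL} we use the characteristics of the complex Burgers
equation. Instead of following them individually, we balance their flux in the
steady state. This avoids union bounds, which matters because the effect we
want to detect is itself only logarithmic in $N$.

\medskip\noindent
{\it Step 2. Comparison with the harmonic problem.}
A weighted sum of the heats supplied by the baths is the pairing of a weighted
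force field with the mean velocity field of the steady state. We write the
former as a gradient, plus a constant antisymmetric matrix applied to the
force, plus a remainder. The gradient does not contribute, and the second term
is evaluated by integration by parts. The remainder is controlled by Step~1 and
by the entropy production $\sigma$, which plays the role of a Dirichlet form.
As a result, the current differs from that of the linearized system by
$O(\sqrt{\sigma/N})$. Both the current and $\sigma$ turn out to be of order
$N^{-1}\log N$, so this error is negligible.

\medskip
Several of the techniques have precedents. Rigidity was combined with Dirichlet
form estimates for log-gases in \cite{ESY,BEY}. Decomposing a current modulo
terms that vanish by stationarity is the principle of Varadhan's non-gradient
method \cite{Va}. The orthogonality of the mean velocity to gradients is well
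known in stochastic thermodynamics, see e.g.\ \cite{DSI}. Our bound on the
temperature gradient, and the self-improving inequality for the current, are
nonlinear analogues of arguments in \cite{BLL}. For local equilibrium we drive
two systems by the same noise, as in \cite{BEYY}.

We note that \eqref{sde} is overdamped and has a bath at every particle. Our
results do not cover Hamiltonian dynamics or the oscillator lattices of
\cite{BLLO}.

\section{Statement of the main results}

Configurations satisfy $x_1<\dots<x_N<x_1+N$ and are extended by
$x_{j+N}=x_j+N$. All other sequences are $N$-periodic, and sums over particle
labels run over one period unless indicated otherwise. We identify
configurations that differ by a common translation. The state space is then the
open simplex $\Sigma$ of the gaps $g_j=x_{j+1}-x_j$. Set
\[
 H=-\sum_{1\le j<k\le N}\log\sin\frac{\pi(x_k-x_j)}N,\qquad
 F_j=-\partial_jH,\qquad
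 \cL=\sum_j\big(T_j\partial_j^2+F_j\partial_j\big),
\]
so that $\cL$ is the generator of \eqref{sde}.

Fix an arbitrarily small $\theta>0$. A \emph{profile} is a vector
$T\in\cT=[\theta,1-\theta]^N$. By Lemma \ref{lem:ness} below, each profile has
a unique invariant probability measure $\mu_T$ on $\Sigma$. We write $\E$ for
its expectation. The heat absorbed from the $j$-th bath per unit time is the
mean rate of the Stratonovich differential $\partial_jH\circ\rd x_j$ \cite{Se}.
This heat and the entropy production are
\begin{equation}\label{Q}
 Q_j=\E\big[T_j\partial_j^2H-F_j^2\big],\qquad
 \sigma=-\sum_j\frac{Q_j}{T_j}.
\end{equation}
We will see that $\sum_jQ_j=0$. Given a label $L$ and temperatures $T_\pm$, a
profile is \emph{self-consistent} if
\[
 T_0=T_+,\qquad T_L=T_-,\qquad Q_j=0\quad\text{for }j\not\equiv0,L\pmod N.
\]
Its heat current is $J=Q_0=-Q_L$.

The constants $C,c>0$ depend only on $\theta$ and on any functions fixed in the
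statement. Constants that may depend on $N$ are written $C_N$. We always assume
that $N$ is large.

\begin{theorem}\label{thm:main}
Let $\theta<T_-<T_+<1-\theta$ and $\alpha=L/N\in[\theta,1-\theta]$. For
$N\ge N_0(\theta,T_-,T_+)$ there is a self-consistent profile in $\cT$. Let
$\tau$ be the function which is affine on $[0,\alpha]$ and on $[\alpha,1]$,
with $\tau(0)=\tau(1)=T_+$ and $\tau(\alpha)=T_-$. Then every self-consistent
profile in $\cT$ satisfies
\begin{equation}\label{main}
 \max_{1\le j\le N}\Big|T_j-\tau\Big(\frac jN\Big)\Big|\le C\varepsilon_N,
 \qquad
 J=\frac{\log N}{4N}\Big(\frac{T_+-T_-}{\alpha}+\frac{T_+-T_-}{1-\alpha}
 +O(\varepsilon_N)\Big),
\end{equation}
where $\varepsilon_N=(\log N)^{-1/2}\log\log N$.
\end{theorem}

The two terms in $J$ are the temperature gradients along the two arcs joining
the hot particle to the cold one. Thus the conductivity is $\frac14\log N$ to
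leading order, independently of the temperature. The same law holds when a
smooth profile is imposed on all the baths.

\begin{theorem}\label{thm:smooth}
Let $\tau:\R/\Z\to[\theta,1-\theta]$ and $\varphi:\R/\Z\to\R$ be smooth, and
let $T_j=\tau(j/N)$. Then
\[
 \sum_j\varphi\Big(\frac jN\Big)Q_j=\frac{\log N}{4N}\int_0^1\varphi'\tau'
 +O\Big(\frac{\sqrt{\log N}}N\Big).
\]
In particular,
$\sigma=\frac{\log N}{4N}\int_0^1(\tau'/\tau)^2+O(N^{-1}\sqrt{\log N})$.
\end{theorem}

For the local statistics, fix $n\ge1$ and let $\nu_j(T)$ be the law of
$(\log g_j,\dots,\log g_{j+n-1})$ under $\mu_T$. Let $\nu^\beta$ be the law of
the same vector under the circular $\beta$-ensemble $Z^{-1}e^{-\beta H}$ on
$\Sigma$. It does not depend on $j$. We denote by $\dist$ the quadratic
Wasserstein distance on Euclidean $\R^n$.

\begin{theorem}\label{thm:local}
Let $T$ be a profile from Theorem \ref{thm:main} or Theorem \ref{thm:smooth}.
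For every label $i$ and every $n\le N^{3/4}$,
\[
 \dist\big(\nu_i(T),\nu^{1/T_i}\big)\le C\sqrt n\,N^{-1/8}\log N.
\]
\end{theorem}

Hence local equilibrium holds at every particle, including the two thermostatted
ones, without averaging over labels.

\medskip
{\it Remark.} The restriction $T_j<1$ is natural: in equilibrium the two terms
in $Q_j$ are integrable if and only if $\beta>1$. We do not claim that the
self-consistent profile is unique, and we make no statement about temperature
vectors outside $\cT$.

\medskip
Section \ref{sec:ness} collects exact identities for the steady state. Step 1
is carried out in Section \ref{sec:rig}. Step 2 is the subject of Section
\ref{sec:harm}, which ends with the proofs of Theorems \ref{thm:main} and
\ref{thm:smooth}. Theorem \ref{thm:local} is proved in Section \ref{sec:local}.

\section{The steady state}\label{sec:ness}

We use the notation
\[
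 K(s)=\frac\pi N\cot\frac{\pi s}N=\sum_{k\in\Z}\frac1{s+kN},\qquad
 w(s)=-K'(s)=K(s)^2+\frac{\pi^2}{N^2}=\sum_{k\in\Z}\frac1{(s+kN)^2},
\]
where conditionally convergent series are summed symmetrically. Then
$F_j=\sum_{k\ne j}K(x_j-x_k)$. Let
$W_j=\partial_j^2H=\sum_{k\ne j}w(x_j-x_k)$ and $W=\sum_jW_j$. For
$z=E+\ii\eta$ define
\[
 P(z)=\prod_{j=1}^N\sin\frac{\pi(x_j-z)}N,\qquad
 m(z)=-\frac{P'(z)}{P(z)}=\sum_jK(x_j-z)=\sum_{j\in\Z}\frac1{x_j-z}.
\]
For fixed $N$, $m(z)\to\ii\pi$ exponentially fast as $\eta\to\infty$, uniformly
in $E$ and $x$.

\begin{lemma}
With $W_*=\frac{\pi^2}3(N-N^{-1})$ we have
\begin{equation}\label{cubic}
 \sum_j\Big(3F_j^2-3W_j-\frac{\pi^2}{N^2}\Big)K(x_j-z)=m^3-3mm'+m'',
 \qquad |F|^2=W-W_*.
\end{equation}
\end{lemma}

\begin{proof}
The right side of the first identity equals $-P'''/P$. By separating the $j$-th
factor of $P$ we find $P'''(x_j)/P'(x_j)=3(F_j^2-W_j)-\pi^2/N^2$. Hence the
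difference of the two sides is entire and $N$-periodic. Its limits at
$\pm\ii\infty$ are finite and opposite, so it vanishes. The second identity
follows by letting $\eta\to\infty$.
\end{proof}

\begin{lemma}\label{lem:ness}
Let $T\in\cT$.
\begin{enumerate}
\item[(a)] The particles never collide. There is a unique invariant probability
measure $\mu_T$ on $\Sigma$, and it has a smooth positive density $f$. We have
$\E W\le CN$, and $\E\cL G=0$ for all $G\in C^2(\overline\Sigma)$. The map
$T\mapsto(Q_j)_j$ is continuous.
\item[(b)] The mean velocity $v_j=F_j-T_j\partial_j\log f$ belongs to
$L^2(\mu_T)$. If $\psi$ and $G$ are smooth on $\Sigma$, with
$|\psi|^2+|\nabla\psi|+|\nabla G|^2\le C_NW$ and $|G|\le C_N(1+H)$, then
\begin{equation}\label{ibp}
 \E[\psi v_j]=\E[\psi F_j+T_j\partial_j\psi],\qquad \E[\nabla G\cdot v]=0.
\end{equation}
\item[(c)] With $\bar A=\E\nabla^2H$,
\begin{gather}
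 \E[F_jv_i]=\E[F_iF_j]-T_i\bar A_{ij},\qquad Q_j=-\E[F_jv_j],\label{Fv}\\
 \sum_jQ_j=0,\qquad \sigma=\sum_j\frac{\E v_j^2}{T_j}\le CN.\label{sigma}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The functions $H$ and $W$ are nonnegative and diverge at $\partial\Sigma$.
By \eqref{cubic},
\[
 \cL H=\sum_jT_jW_j-|F|^2\le W_*-\theta W,\qquad
 \cL(H^2)\le2H(W_*-\theta W)+2W\le C_N-\theta HW.
\]
The Lyapunov criteria for elliptic diffusions \cite[Chapters 3 and 4]{Kh} give
non-explosion, the assertions on $\mu_T$ and $f$, and the bounds
$\E W\le W_*/\theta$ and $\E[HW]\le C_N$. Since $F$ is integrable, It\^o's
formula gives $\E\cL G=0$.

For fixed $N$, the bound on $\E[HW]$ shows that the measures $\mu_T$ are tight
on $\Sigma$ and integrate $W$ uniformly. Solutions of \eqref{sde} depend
continuously on the initial point and on $T$. So every limit point of
$\mu_{T'}$ as $T'\to T$ is invariant for $T$ and equals $\mu_T$. The integrand
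in \eqref{Q} is continuous and bounded by $W$, hence $Q_j$ is continuous.

(b) We use the following theorem of Bogachev and R\"ockner \cite{BR}, see also
\cite[Section 3.1]{BKRS}. Let $\mu$ be a probability measure on $\R^d$, let
$b\in L^2(\mu;\R^d)$, and suppose that
$\int(\Delta G+b\cdot\nabla G)\rd\mu=0$ for all $G\in C_c^\infty$. Then $\mu$
has a density $f$ with $\sqrt f\in H^1$, and $\nabla f/f$ is the orthogonal
projection of $b$ onto the closure of $\{\nabla G:G\in C_c^\infty\}$ in
$L^2(\mu;\R^d)$.

The gap process has a constant nondegenerate diffusion matrix in the affine
space containing $\Sigma$. Hence the theorem applies after a linear change of
variables. It shows that $v\in L^2$ and that $\nabla\log f$ is an $L^2$-limit
of gradients of functions smooth on $\overline\Sigma$.

For compactly supported $\psi$ and $G$, \eqref{ibp} follows from integration by
parts and $\E\cL G=0$. In general we multiply $\psi$ and $G$ by $\chi(H/M)$,
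where $\chi\in C_c^\infty(\R)$ equals one on $[0,1]$. The extra terms are
bounded by $C_NW/M$ and by $C_N\sqrt W|v|\one_{H\ge M}$, so their expectations
vanish as $M\to\infty$. By approximation we also get
$\E[\nabla\log f\cdot v]=0$.

(c) The choice $\psi=F_j$ gives \eqref{Fv}, and $G=H$ gives $\sum_jQ_j=0$.
Moreover,
\[
 \sum_j\frac{\E v_j^2}{T_j}
 =\sum_j\frac{\E[F_jv_j]}{T_j}-\E[\nabla\log f\cdot v]=\sigma.
\]
By the Schwarz inequality this implies $\sigma\le\sum_j\E F_j^2/T_j\le CN$.
\end{proof}

\section{Rigidity for arbitrary temperatures}\label{sec:rig}

In this section $T\in\cT$ is any profile. We write $s_{j,r}=x_{j+r}-x_j$ for
$r\ge1$.

\begin{theorem}\label{thm:rig}
For each label $i$ there is a random variable $\lambda_i\ge1$ with
$\E e^{\lambda_i}\le C$ such that
\begin{equation}\label{rig}
 |s_{i,r}-r|\le C(\lambda_i+\log r)^2\quad\text{for all }r\ge1,\qquad
 |m(x_i+\ii)|\le C\lambda_i^4.
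\end{equation}
\end{theorem}

The force is singular, so we also need two estimates at short distances.

\begin{proposition}\label{prop:cluster}
For every $r\ge1$,
\[
 \sum_j\E\big[s_{j,r}^{-2}\one_{s_{j,r}\le1}\big]\le CNr^{-6}.
\]
\end{proposition}

\begin{proposition}\label{prop:force}
For every $i$ we have $\E F_i^2+\E W_i\le C(1+\sigma)$. Moreover,
\begin{equation}\label{DT}
 D(T):=\sum_j(T_{j+1}-T_j)^2\le C(1+\sigma)\sigma.
\end{equation}
\end{proposition}

\subsection{The flux inequality}

For $\eta>0$ we introduce the following functions of $(x,z)$:
\[
 y=\im m>0,\qquad \delta=m-\ii\pi,\qquad X=\eta\delta,\qquad
 \cN=-\frac1\pi\im\log P.
\]
The branch is chosen so that $\cN(E+\ii0)=j$ for $x_j<E<x_{j+1}$. Thus $\cN$ is
a smoothed particle label, and
\begin{equation}\label{label}
 \partial_E\cN=\frac y\pi,\qquad\partial_\eta\cN=\frac{\re m}\pi,\qquad
 \cN(z+N)=\cN(z)+N.
\end{equation}
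Since $\sum_{j\in\Z}|x_j-z|^{-2}=y/\eta$, we have
\begin{equation}\label{ward}
 \sum_{j\in\Z}|x_j-z|^{-p}\le y\eta^{1-p}\quad(p\ge2),\qquad
 |m'|\le\frac y\eta,\qquad|m''|\le\frac{2y}{\eta^2}.
\end{equation}

The addition formula $K(a-b)(K(a)-K(b))=-K(a)K(b)-\pi^2/N^2$ gives
\[
 -\cL\log P=\frac{m^2+\pi^2}2+\sum_{j\in\Z}\frac{T_j-\frac12}{(x_j-z)^2},
 \qquad
 \cL m=mm'+\sum_{j\in\Z}\frac{2T_j-1}{(x_j-z)^3}.
\]
To remove the term $mm'$ we subtract the derivative along the characteristics.
Let
\[
 \cD=(\re m)\,\partial_E+y\,\partial_\eta,\qquad\cM=\cL-\cD.
\]
Then $\cD m=mm'$ and $\cD\cN=2y\re m/\pi$. Using \eqref{ward}, $|2T_j-1|\le1$
and $|\re m|\le|X|/\eta$, we obtain
\begin{equation}\label{drift}
 \cM\eta=-y,\qquad\Big|\cM X+\frac y\eta X\Big|\le\frac y\eta,\qquad
 |\cM\cN|\le\frac y\eta(1+|X|).
\end{equation}
Next, $\partial_jX=-\eta w(x_j-z)$, where
$|w(x_j-z)|\le(\frac N\pi\sinh\frac{\pi\eta}N)^{-2}\le\eta^{-2}$. Also
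$\partial_j\cN=-\frac1\pi\im K(x_j-z)$, where
$0<\im K(x_j-z)\le\eta^{-1}+\pi/N$. Therefore
\begin{equation}\label{qv}
 \sum_j|\partial_jX|^2\le\frac y\eta\quad(\eta>0),\qquad
 \sum_j(\partial_j\cN)^2\le y\quad(\eta\ge1).
\end{equation}
Up to the common factor $y/\eta$, the variable $X$ thus has a linear restoring
drift and a bounded noise. The next lemma converts this into estimates in the
steady state.

\begin{lemma}\label{lem:flux}
Let $\Psi(x,z)\ge0$ be $N$-periodic in $E$, invariant under common translations
of $x$ and $z$, and $C^2$ up to the boundary of the configuration space. For
$0<\eta_0<\eta_1$,
\[
 \E\int_{\eta_0}^{\eta_1}\!\!\int_0^N\Big(-\cM\Psi-\frac{2y}\eta\Psi\Big)
 \rd E\,\rd\eta\le\E\int_0^N(y\Psi)(E+\ii\eta_1)\,\rd E.
\]
\end{lemma}

\begin{proof}
The function $\iint\Psi$ belongs to $C^2(\overline\Sigma)$, so
$\E\iint\cL\Psi=0$. The planar vector field $(\re m,y)$ has divergence
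$2\re m'$. Hence
\[
 \iint\cD\Psi=\int_{\eta=\eta_1}y\Psi-\int_{\eta=\eta_0}y\Psi
 -\iint2(\re m')\Psi.
\]
We drop the second term and use $|m'|\le y/\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rig}}

We first prove an integrated local law, localized in the label variable. Let
\[
 \omega(t,\eta)=\sum_{k\in\Z}\frac\eta{(t+kN)^2+\eta^2},\qquad
 \cI_i=\int_1^\infty\!\!\int_0^Ne^{|X|^2/4}\,\omega(\cN-i,\eta)\,
 \frac y{\eta^2}\,\rd E\,\rd\eta.
\]

\begin{lemma}\label{lem:I}
We have $\E\cI_i\le C$.
\end{lemma}

\begin{proof}
Write $\omega=\omega(\cN-i,\eta)$ and take $\Psi=\eta^{-1}e^{|X|^2/4}\omega$
for $\eta\ge1$. The Hessian of $X\mapsto e^{|X|^2/4}$ on $\R^2$ has norm
$(\frac12+\frac14|X|^2)e^{|X|^2/4}$. By \eqref{drift}, \eqref{qv} and $T_j\le1$,
\[
 \cM e^{|X|^2/4}\le\frac y\eta\,e^{|X|^2/4}
 \Big(-\frac{|X|^2}4+\frac{|X|}2+\frac12\Big).
\]
We have $|\partial_t\omega|,|\partial_\eta\omega|\le\omega/\eta$ and
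$|\partial_t^2\omega|\le2\omega/\eta^2$. Hence
$|\cM\omega|\le C\frac y\eta(1+|X|)\omega$, and the cross term satisfies
\[
 \sum_j\big|\partial_je^{|X|^2/4}\big|\,|\partial_j\omega|
 \le\frac y\eta|X|e^{|X|^2/4}\omega.
\]
Finally $\cM\eta^{-1}=y\eta^{-2}$. Altogether,
\[
 -\cM\Psi-\frac{2y}\eta\Psi
 \ge\frac y\eta\Psi\Big(\frac{|X|^2}4-C|X|-C\Big)
 \ge\frac{y\omega}{\eta^2}\big(e^{|X|^2/4}-C'\big).
\]
By \eqref{label}, for every configuration and every $\eta$,
\[
 \int_0^Ny\omega\,\rd E=\pi\int_0^N\omega(t,\eta)\,\rd t=\pi^2.
\]
We apply Lemma \ref{lem:flux} with $\eta_0=1$ and let $\eta_1\to\infty$. Since
$X\to0$ uniformly, the boundary term tends to zero. Thus $\E\cI_i\le\pi^2C'$.
\end{proof}

Set $\lambda_i=\log(e+\cI_i)$. The rest of the proof is deterministic.

\medskip\noindent
{\it A pointwise bound.} Suppose that $\eta\ge2$ and $|\delta(z)|\le1$, so that
$2\le y(z)\le5$. By Harnack's inequality, $\frac23\le y\le15$ on the unit disc
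around $z$, and there $|m'|\le30/\eta$ by \eqref{ward}. Consequently $X$ and
$\cN$ vary by at most $C$ on this disc. Restricting the integral $\cI_i$ to the
disc gives
\[
 \cI_i\ge c\,e^{(|X(z)|-C)_+^2/4}\,(\eta+|\cN(z)-i|)^{-3}.
\]
We have shown that
\begin{equation}\label{point}
 \eta\ge2,\ |\delta(z)|\le1\quad\Longrightarrow\quad
 |\delta(z)|\le\frac{C_1}\eta\big(\lambda_i+\log(\eta+|\cN(z)-i|)\big).
\end{equation}

\medskip\noindent
{\it Level curves of the label.} By \eqref{label}, the equation
$\cN(\xi+\ii\eta)=t$ defines a smooth real function $\xi(t,\eta)$, with
\[
 \partial_t\xi=\frac\pi y,\qquad\partial_\eta\xi=-\frac{\re m}y.
\]
Fix $r\ge1$, and put $\Lambda=\lambda_i+\log r$ and $h=C_2\Lambda$. Consider
the points $z=\xi(t,\eta)+\ii\eta$ with $|t-i|\le r+6h$ and $\eta\ge h$. They
satisfy $\eta+|t-i|\le8\eta r$. If $C_2$ is large, \eqref{point} shows that at
these points $|\delta|\le1$ implies
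\begin{equation}\label{small}
 |\delta|\le\frac{C_1(\Lambda+\log8\eta)}\eta\le\frac12.
\end{equation}
For fixed $t$, $\delta$ is continuous in $\eta$ and tends to zero at infinity.
Hence \eqref{small} holds at all these points. In particular $y\ge2$, and
\[
 |\partial_t\xi-1|+|\partial_\eta\xi|\le|\delta|\le\frac{C\Lambda}\eta,
 \qquad h\le\eta\le h+r.
\]
Join $(t,h)$ to $(t',h)$ by going up to the height $h+r$, across, and down.
Integration along this path gives
\begin{equation}\label{osc}
 |\xi(t,h)-\xi(t',h)-(t-t')|\le C\Lambda^2,\qquad|t-i|,|t'-i|\le r+6h.
\end{equation}

\medskip\noindent
{\it From smoothed labels to particles.} By \eqref{label},
\[
 \pi\big(\cN(E+\ii h)-\cN(E+\ii0)\big)
 =\sum_{j\in\Z:\,x_j\ne E}\arctan\frac h{x_j-E}.
\]
The elementary inequality
$|\arctan a-\frac a{1+a^2}|\le\frac{\pi a^2}{1+a^2}$ bounds the modulus of the
right side by $h|\re m|+\pi hy$, evaluated at $E+\ii h$. Taking $E=\xi(t,h)$
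and using \eqref{small}, we get $|\cN(\xi(t,h)+\ii0)-t|\le5h$ for
$|t-i|\le r+6h$. It follows that
\[
 \xi(j-6h,h)\le x_j\le\xi(j+6h,h),\qquad j\in\{i,i+r\}.
\]
Together with \eqref{osc}, this proves the first bound in \eqref{rig}.

For the second bound take $r=1$, $z_0=\xi(i,h)+\ii h$ and $z=x_i+\ii$. Then
$|z-z_0|\le C\lambda_i^2$ and $|m(z_0)|\le4$. Since $|x_j-z|\ge1$, we have
$|x_j-z_0|\le(1+|z-z_0|)|x_j-z|$. Thus
\[
 |m(z)-m(z_0)|\le\sum_{j\in\Z}\frac{|z-z_0|}{|x_j-z||x_j-z_0|}
 \le(1+|z-z_0|)^2\,\frac{y(z_0)}h\le C\lambda_i^4.
\]
This proves Theorem \ref{thm:rig}.\qed

\subsection{Estimates at short distances}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
Let $Y=\im X=\eta(y-\pi)$, $\psi(Y)=(Y-3)_+^6$ and $\Psi=\eta^{-2}\psi(Y)$. By
\eqref{drift} and \eqref{qv}, and since $(Y-1)\psi'\ge6\psi$,
\[
 -\cM\Psi-\frac{2y}\eta\Psi\ge\frac y{\eta^3}\big((Y-1)\psi'-4\psi-\psi''\big)
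 \ge\frac y{\eta^3}\big(\psi-C\one_{Y>3}\big).
\]
The function $\Psi$ vanishes for large $\eta$. Lemma \ref{lem:flux} and
monotone convergence as $\eta_0\to0$ give
\begin{equation}\label{cl}
 \E\int_0^\infty\!\!\int_0^N\frac y{\eta^3}\psi(Y)\,\rd E\,\rd\eta
 \le C\,\E\int_0^\infty\!\!\int_0^N\frac y{\eta^3}\one_{Y>3}\,\rd E\,\rd\eta.
\end{equation}

We first bound the right side. Let $\rho=1/g_j$ on $[x_j,x_{j+1})$, and let
$\rho^*(E)$ be the supremum over $\eta>0$ of the Poisson integral of $\rho$ at
$E+\ii\eta$. Consider
\[
 \eta y=\sum_{j\in\Z}\frac{\eta^2}{(x_j-E)^2+\eta^2}.
\]
The two neighbors of $E$ contribute at most $2$. Every other term is at most
the average of the same kernel over the adjacent gap on the side of $E$. Hence
$\eta y\le2+\pi\eta\rho^*(E)$. If $Y>3$, this forces $\pi\eta\rho^*>1$ and
$y\le3\pi\rho^*$. We integrate in $\eta$ and use the maximal inequality in
$L^3(\R/N\Z)$, whose constant is independent of $N$ by scaling. The right side
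of \eqref{cl} is therefore at most
\[
 C\,\E\int_0^N(\rho^*)^3\le C\,\E\int_0^N\rho^3
 =C\,\E\sum_jg_j^{-2}\le C\,\E W\le CN.
\]

On the left side of \eqref{cl}, periodicity gives
\[
 \int_0^Ny\psi(Y)\,\rd E=\sum_{j=1}^N\int_\R\frac{\eta\,\psi(Y)}{|x_j-z|^2}\,\rd E.
\]
Let $r\ge40$ and $s=s_{j,r}\le1$. For $E\in[x_j,x_j+s]$ and $\eta\in[s,2s]$ we
have $\eta y\ge r/2$, so $\psi(Y)\ge(r/4)^6$. This square contributes at least
$cr^6s^{-2}$ to the $j$-th term of the double integral. The claim follows for
$r\ge40$. For $r<40$ it follows from $\sum_js_{j,r}^{-2}\le W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:force}]
Let $z=x_i+\ii$ and
\[
 \chi_j=\im K(x_j-z)=\sum_{k\in\Z}\frac1{1+(x_j-x_i+kN)^2}.
\]
Then $\chi_i\ge1$, $|\partial_j\chi_j|\le\chi_j\le C$ and $\sum_j\chi_j=y(z)$.
Set $Z=\E\sum_j\chi_jF_j^2$ and $Z'=\E\sum_j\chi_jW_j$, which are finite. We
take the imaginary part of the first identity in \eqref{cubic} and use
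\eqref{ward} and \eqref{rig}. This gives
\[
 |Z-Z'|\le C\,\E(1+|m(z)|)^3\le C.
\]
Next we apply \eqref{ibp} with $\psi=\chi_jF_j$ and sum over $j$:
\[
 Z-(1-\theta)Z'\le\E\sum_j\chi_j(F_j^2-T_jW_j)
 =\E\sum_j\big(\chi_jF_jv_j-T_jF_j\partial_j\chi_j\big)
 \le C\sqrt Z(\sqrt\sigma+1).
\]
Thus $\theta Z\le C+C\sqrt Z(1+\sqrt\sigma)$, and $Z+Z'\le C(1+\sigma)$. This
proves the first claim.

For the second, subtract from \eqref{Fv} the same identity with $i$ and $j$
exchanged. For neighboring labels we get
\[
 (T_j-T_{j+1})\,\E w(g_j)=\E\big[F_{j+1}v_j-F_jv_{j+1}\big].
\]
By Jensen's inequality and \eqref{rig}, $\E w(g_j)\ge(\E g_j)^{-2}\ge c$. Hence
$(T_j-T_{j+1})^2\le C(1+\sigma)\E[v_j^2+v_{j+1}^2]$, and \eqref{DT} follows
from \eqref{sigma}.
\end{proof}

We now put these estimates into the form in which they will be used. Define
$b_{j,r}$ and $\zeta_{j,r}$ by
\begin{equation}\label{taylor}
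 \frac1{s_{j,r}}=\frac1r-\frac{s_{j,r}-r}{r^2}+b_{j,r},\qquad
 b_{j,r}=\frac{(s_{j,r}-r)^2}{r^2s_{j,r}},\qquad
 \zeta_{j,r}=\E s_{j,r}^{-2}-r^{-2}.
\end{equation}
We write $s_r^{-1}$, $b_r$, $\zeta_r$ for the corresponding vectors indexed by
$j$. For a random vector $\psi$ we set
$\|\psi\|=(\E\sum_j|\psi_j|^2)^{1/2}$. Note that $\|v\|^2\le\sigma$.

\begin{corollary}\label{cor}
For all $r\ge1$,
\begin{align*}
 \|b_r\|&\le C\sqrt N\,r^{-11/4},&
 \|s_r^{-1}-r^{-1}\|&\le C\sqrt N\,r^{-7/4},\\
 \sum_j|\zeta_{j,r}|&\le CN\,r^{-11/4},&
 \|\zeta_r\|&\le C\sqrt{(1+\sigma)N}\,r^{-11/4}.
\end{align*}
\end{corollary}

\begin{proof}
Write $s=s_{j,r}$. By \eqref{rig}, $\E|s-r|^p\le C_pr^{p/4}$ for every $p\ge1$.
We distinguish three events.

On $\{s\ge r/2\}$ we have $b_{j,r}\le2(s-r)^2r^{-3}$ and
$|s^{-2}-r^{-2}|\le16|s-r|r^{-3}$. By \eqref{rig}, both have $L^2$ norm at most
$Cr^{-3}\log^4(2+r)\le Cr^{-11/4}$.

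On $\{1<s<r/2\}$ both quantities are at most $1$, and this event has
probability at most $Cr^{-6}$.

On the remaining event we have $s\le1$, $b_{j,r}\le s^{-1}$ and
$|s^{-2}-r^{-2}|\le s^{-2}$. The numbers $q_j=\E[s^{-2}\one_{s\le1}]$ satisfy
$\sum_jq_j\le CNr^{-6}$ by Proposition \ref{prop:cluster}. They satisfy
$q_j\le\E W_j\le C(1+\sigma)$ by Proposition \ref{prop:force}. Hence
$\sum_jq_j^2\le C(1+\sigma)Nr^{-6}$.

This proves the bounds on $b_r$ and $\zeta_r$. The bound on $s_r^{-1}-r^{-1}$
follows from \eqref{taylor}.
\end{proof}

\section{Comparison with the harmonic problem}\label{sec:harm}

Let $u_j=x_j-j$, and let $U$ be the shift, $(Uu)_j=u_{j+1}$. By \eqref{taylor},
\begin{equation}\label{F}
 F=\sum_{r\ge1}(U^{-r}-1)s_r^{-1}=-Au+\sum_{r\ge1}(U^{-r}-1)b_r,\qquad
 A=\sum_{r\ge1}\frac{2-U^r-U^{-r}}{r^2}.
\end{equation}
The matrix $A$ is the Hessian of $H$ at the equally spaced configuration. Its
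eigenvectors and eigenvalues are
\[
 e_l=\big(e^{2\pi\ii lj/N}\big)_j,\qquad
 a_l=\frac{2\pi^2}{N^2}|l|(N-|l|)\quad(|l|\le N),
\]
where $l$ is understood modulo $N$. For a periodic sequence $q$ we set
$\hat q(k)=\frac1N\sum_jq_je^{2\pi\ii kj/N}$. For $1\le|k|\le N/2$ define
\[
 \kappa_k=\frac1{2N}\sum_{l\bmod N}\frac{(a_l-a_{l+k})^2}{a_l+a_{l+k}}.
\]
For the linear force $-Au$ one would have $\hat Q(k)=\kappa_k\hat T(k)$. The
main estimate of this section bounds the effect of the nonlinearity by the
entropy production.

\begin{theorem}\label{thm:harm}
For every $T\in\cT$ and $1\le|k|\le N/2$,
\begin{equation}\label{harm}
 N\big|\hat Q(k)-\kappa_k\hat T(k)\big|\le C|k|\,\Delta,\qquad
 \Delta:=\min\Big\{1,\ (1+\sigma)\sqrt{\frac\sigma N}\Big\}.
\end{equation}
Moreover,
\begin{equation}\label{kappa}
 \kappa_k=\frac{\pi^2k^2}{N^2}\Big(\log\frac N{|k|}+O(1)\Big).
\end{equation}
\end{theorem}

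\subsection{Decomposition of the weighted force}

Fix $k$, and let $\Phi$ be the diagonal matrix with entries
$e^{2\pi\ii kj/N}$, so that $\Phi e_l=e_{l+k}$. Transposes and dot products are
taken without complex conjugation. Define the matrix $S$ by
\[
 Se_l=\frac{a_l-a_{l+k}}{a_l+a_{l+k}}\,e_{l+k}.
\]
The denominators are positive because $k\not\equiv0$.

\begin{lemma}\label{lem:S}
The matrix $S$ is antisymmetric. The matrix $(\Phi-S)A$ is symmetric and
annihilates constants. For all $r\ge1$ and all $j$,
\begin{equation}\label{S}
 \|S(U^{-r}-1)\|_{\rm op}\le\frac{4\pi|k|r}N,\qquad
 |S_{j,j+r}|\le\frac{4\pi|k|\sqrt r}N.
\end{equation}
\end{lemma}

\begin{proof}
The transpose of the map $e_l\mapsto\gamma(l)e_{l+k}$ is
$e_l\mapsto\gamma(-l-k)e_{l+k}$. The substitution $l\to-l-k$ exchanges $a_l$
and $a_{l+k}$. This proves the first two statements, since
\[
 (\Phi-S)Ae_l=\frac{2a_la_{l+k}}{a_l+a_{l+k}}\,e_{l+k}.
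\]

The matrix $S(U^{-r}-1)$ maps each $e_l$ to a multiple of $e_{l+k}$, and the
factor vanishes for $l=0$. For $1\le|l|\le N/2$ we have
\[
 a_l\ge\frac{\pi^2|l|}N,\qquad|a_l-a_{l+k}|\le\frac{2\pi^2|k|}N,\qquad
 |e^{-2\pi\ii lr/N}-1|\le\frac{2\pi|l|r}N.
\]
This gives the first bound in \eqref{S}.

For the second bound we may assume $r<N$. Let $\one_j$ denote the $j$-th
coordinate vector. Since $S_{jj}=0$,
\[
 S_{j,j+r}=\one_j\cdot S(\one_{j+r}-\one_j)
 =\one_j\cdot S(U^{-1}-1)(\one_j+\dots+\one_{j+r-1}).
\]
The last vector has Euclidean norm $\sqrt r$, so the first bound applies.
\end{proof}

\begin{lemma}\label{lem:dec}
There is a function $G$, whose real and imaginary parts satisfy the conditions
of Lemma \ref{lem:ness}(b), such that
\[
 \Phi F=\nabla G+SF+R,\qquad\|R\|\le\frac{C|k|}{\sqrt N}.
\]
\end{lemma}

\begin{proof}
Take
\[
 G=-\frac12u\cdot(\Phi-S)Au
 +\sum_j\sum_{r\ge1}\Phi_{jj}\int_r^{s_{j,r}}\frac{(t-r)^2}{r^2t}\,\rd t.
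\]
This function is translation invariant by Lemma \ref{lem:S}. Since
$|s_{j,r}-r|\le N$, the part $r>2N$ of the series converges uniformly together
with its derivatives. The other terms have at most logarithmic singularities at
$s_{j,r}=0$. Thus $|G|\le C_N(1+H)$ and $|\nabla G|^2\le C_NW$.

By the symmetry of $(\Phi-S)A$,
\[
 \nabla G=-(\Phi-S)Au+\sum_{r\ge1}(U^{-r}-1)\Phi b_r.
\]
Comparing with \eqref{F}, we see that the linear terms cancel:
\[
 R=(\Phi-S)F-\nabla G
 =\sum_{r\ge1}\big(\Phi U^{-r}-U^{-r}\Phi-S(U^{-r}-1)\big)b_r.
\]
The commutator has operator norm at most $2\pi|k|r/N$. By \eqref{S} and
Corollary \ref{cor},
\[
 \|R\|\le\frac{C|k|}N\sum_{r\ge1}r\|b_r\|\le\frac{C|k|}{\sqrt N}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:harm}}

By \eqref{Fv}, $N\hat Q(k)=-\E[\Phi F\cdot v]$. We insert Lemma \ref{lem:dec}.
The gradient does not contribute, by \eqref{ibp}. The remainder contributes at
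most $C|k|\sqrt{\sigma/N}$, which is at most $C|k|\Delta$ because
$\sigma\le CN$.

For the term $SF$ we use \eqref{Fv}. The covariances $\E[F_iF_j]$ cancel by
antisymmetry. With $\mathsf T=\operatorname{diag}(T_j)$ we obtain
\begin{equation}\label{trace}
 -\E[SF\cdot v]=\sum_{i,j}T_iS_{ij}\bar A_{ij}
 =\Tr(\mathsf TSA)+\Tr\big(\mathsf TS(\bar A-A)\big).
\end{equation}
We compute the first trace in the basis $(e_l)$ and symmetrize under
$l\to-l-k$:
\[
 \Tr(\mathsf TSA)=\hat T(k)\sum_{l\bmod N}a_l\,\frac{a_l-a_{l+k}}{a_l+a_{l+k}}
 =N\kappa_k\hat T(k).
\]
For the second trace, differentiation of \eqref{F} gives
\[
 \bar A-A=\sum_j\sum_{r\ge1}\zeta_{j,r}
 (\one_{j+r}-\one_j)(\one_{j+r}-\one_j)^{\mathsf t}.
\]
Using the antisymmetry of $S$ and \eqref{S}, we get
\[
 \big|\Tr\big(\mathsf TS(\bar A-A)\big)\big|
 =\Big|\sum_j\sum_{r\ge1}\zeta_{j,r}(T_{j+r}-T_j)S_{j,j+r}\Big|
 \le\frac{C|k|}N\sum_{r\ge1}\sqrt r\sum_j|\zeta_{j,r}||T_{j+r}-T_j|.
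\]
We estimate this in two ways. From $|T_{j+r}-T_j|\le1$ and Corollary \ref{cor},
it is at most $C|k|$. On the other hand, $\sum_j(T_{j+r}-T_j)^2\le r^2D(T)$. By
the Schwarz inequality, Corollary \ref{cor} and \eqref{DT}, it is also at most
\[
 \frac{C|k|}N\sqrt{D(T)}\sqrt{(1+\sigma)N}\sum_{r\ge1}r^{3/2-11/4}
 \le C|k|(1+\sigma)\sqrt{\frac\sigma N}.
\]
This proves \eqref{harm}.

To prove \eqref{kappa} we may take $k>0$ and sum over $-N/2<l\le N/2$. Each
summand in $2N\kappa_k$ is at most $|a_l-a_{l+k}|\le2\pi^2k/N$. So the terms
with $|l|\le2k$ contribute $O(k^2/N)$. For $2k<|l|\le N/2$, the formula for
$a_l$ gives
\[
 \frac{(a_l-a_{l+k})^2}{a_l+a_{l+k}}
 =\frac{\pi^2k^2}{N|l|}\Big(1+O\Big(\frac k{|l|}+\frac{|l|}N\Big)\Big).
\]
Summation yields $2N\kappa_k=\frac{2\pi^2k^2}N\big(\log\frac Nk+O(1)\big)$.\qed

\subsection{The current and the profile}

In both theorems we first bound the entropy production, using the implication
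\begin{equation}\label{boot}
 \sigma\le C\frac{\log N}N+C\Delta\quad\Longrightarrow\quad
 \sigma+D(T)\le C'\frac{\log N}N,\qquad\Delta\le C'\frac{\sqrt{\log N}}N.
\end{equation}
Indeed, $\Delta\le1$ shows that $\sigma$ is bounded. Then
$\Delta\le C\sqrt{\sigma/N}$, and we solve a quadratic inequality for
$\sqrt\sigma$. The bound on $D(T)$ follows from \eqref{DT}.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $\varphi_j=\varphi(j/N)$. Since $\hat Q(0)=0$,
\[
 \sum_j\varphi_jQ_j=N\sum_{k\ne0}\hat\varphi(-k)\hat Q(k),
\]
where $-N/2<k\le N/2$. The coefficients $\hat\varphi(k)$ and $\hat T(k)$ are
$O(|k|^{-4})$. They differ from the corresponding Fourier coefficients of the
functions $\varphi$ and $\tau$ by $O(N^{-4})$. Theorem \ref{thm:harm} and
Parseval's identity therefore give
\[
 \sum_j\varphi_jQ_j=\frac{\log N}{4N}\int_0^1\varphi'\tau'
 +O\Big(\frac1N+\Delta\Big).
\]
For $\varphi=-1/\tau$ the left side equals $\sigma$. Hence \eqref{boot} applies
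and gives the required bound on $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove \eqref{main} for any self-consistent profile in $\cT$, allowing
also $T_+=T_-$. Self-consistency means that
\[
 N\hat Q(k)=J(1-e^{2\pi\ii k\alpha}),\qquad
 \sigma=J\Big(\frac1{T_-}-\frac1{T_+}\Big)\le C|J|.
\]
Theorem \ref{thm:harm} with $k=1$ gives $|J|\le CN^{-1}\log N+C\Delta$. Thus
\eqref{boot} applies, and $J_*=NJ/\log N$ is bounded.

Let $M=\lfloor\log^2N\rfloor$. For $1\le|k|\le M$ we have
$\log(N/|k|)=\log N+O(\log\log N)$. Dividing \eqref{harm} by $N\kappa_k$, we
find
\[
 \hat T(k)=J_*\,\frac{1-e^{2\pi\ii k\alpha}}{\pi^2k^2}
 +O\Big(\frac1{|k|\sqrt{\log N}}\Big).
\]
These errors sum to $O(\varepsilon_N)$. For the higher modes we use
$\sum_kk^2|\hat T(k)|^2\le ND(T)/16\le C\log N$, which gives
\[
 \sum_{M<|k|\le N/2}|\hat T(k)|\le C\sqrt{\frac{\log N}M}\le\frac C{\sqrt{\log N}}.
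\]
Let $\Gamma(t)=\sum_{k\ne0}e^{2\pi\ii kt}/(\pi^2k^2)$. This function is
$1$-periodic and equals $\frac13-2t(1-t)$ on $[0,1]$. Fourier inversion gives,
uniformly in $j$,
\begin{equation}\label{profile}
 T_j=\hat T(0)+J_*\big(\Gamma(j/N)-\Gamma(j/N-\alpha)\big)+O(\varepsilon_N).
\end{equation}
The function $\Gamma(t)-\Gamma(t-\alpha)$ is affine on $[0,\alpha]$ and on
$[\alpha,1]$. It equals $2\alpha(1-\alpha)$ at $t=0$ and $t=1$, and
$-2\alpha(1-\alpha)$ at $t=\alpha$. Evaluating \eqref{profile} at $j=0$ and
$j=L$, we obtain
\[
 T_+-T_-=4\alpha(1-\alpha)J_*+O(\varepsilon_N),\qquad
 T_++T_-=2\hat T(0)+O(\varepsilon_N).
\]
Together with \eqref{profile}, these relations prove \eqref{main}.

It remains to prove existence. For $t\in[T_-,T_+]$ fix $T_0=t$ and $T_L=T_-$,
and consider the map
\[
 \mathcal Q_t:[\theta,1-\theta]^{N-2}\to\R^{N-2},\qquad
 (T_j)_{j\ne0,L}\mapsto(Q_j)_{j\ne0,L}.
\]
It is jointly continuous in $t$ and its argument, by Lemma \ref{lem:ness}(a).
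By \eqref{main}, the coordinates of any zero lie within $C\varepsilon_N$ of
$[T_-,T_+]$. For large $N$ there is thus no zero on the boundary of the cube,
and the Brouwer degree of $\mathcal Q_t$ at $0$ is independent of $t$.

We compute the degree for $t=T_-$. Let
$\mathcal V=(1/T_--1/T_j)_{j\ne0,L}$. Since $\sum_jQ_j=0$, we have
$\mathcal Q_{T_-}\cdot\mathcal V=\sigma$. On the boundary of the cube the
profile is not constant, so $\sigma>0$ by \eqref{DT}. Hence the linear homotopy
from $\mathcal Q_{T_-}$ to $\mathcal V$ has no zero on the boundary. The map
$\mathcal V$ has a single zero, with positive Jacobian. The degree is therefore
one, and $\mathcal Q_{T_+}$ has a zero.
\end{proof}

\section{Local equilibrium}\label{sec:local}

We deduce Theorem \ref{thm:local} from a comparison between the steady states
of two profiles.

\begin{lemma}\label{lem:couple}
For $T,T'\in\cT$ there is a coupling of $\mu_T$ and $\mu_{T'}$ such that, for
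every interval $I$ of at most $N$ labels,
\[
 \sum_{j\in I}\E\log^2\frac{g_j}{g_j'}
 \le C\sum_{j\in I}(T_j-T_j')^2+C\sqrt N\log^2N.
\]
The last term can be omitted if $I$ is a full period.
\end{lemma}

\begin{proof}
Drive the two systems by the same Brownian motions, starting from
$\mu_T\otimes\mu_{T'}$. Both marginals are stationary, so the time averages of
the joint law are tight on $\Sigma\times\Sigma$. By the Feller property, any
limit point is a stationary coupling.

Let $\Pi$ be the orthogonal projection onto vectors with sum zero. Set
$d=\Pi(x-x')$ and $\gamma_j=\sqrt{T_j}-\sqrt{T_j'}$. The vector $d$ is a
bounded function on $\Sigma\times\Sigma$, and its drift is $F-F'$. It\^o's
formula for $\sum_{j\in I}d_j^2$ and stationarity give
\begin{equation}\label{ito}
 -\E\sum_{j\in I}d_j(F_j-F_j')=\sum_{j\in I}\sum_l\Pi_{jl}^2\gamma_l^2
 \le\sum_{j\in I}\gamma_j^2+\frac1N\sum_l\gamma_l^2.
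\end{equation}
Let $\chi$ be the periodic indicator of $I$. By \eqref{F}, and since
$d_{j+r}-d_j=s_{j,r}-s_{j,r}'$, the left side equals
\[
 \E\sum_j\sum_{r\ge1}\chi_j\frac{(s_{j,r}-s_{j,r}')^2}{s_{j,r}s_{j,r}'}
 +\E\sum_j\sum_{r\ge1}(\chi_{j+r}-\chi_j)\,d_{j+r}
 \Big(\frac1{s_{j,r}'}-\frac1{s_{j,r}}\Big).
\]
In the first sum we keep only $r=1$ and use $(a-b)^2/(ab)\ge\log^2(a/b)$.

The second sum vanishes if $I$ is a full period. In general, at most $2r$
labels $j$ contribute to it for each $r$. By \eqref{rig} with $i=0$, we have
$\E\max_jd_j^2\le C\log^4N$. By Corollary \ref{cor}, the modulus of the second
sum is thus at most
\[
 C\log^2N\sum_{r\ge1}\sqrt r\,\big\|s_r^{-1}-(s_r')^{-1}\big\|
 \le C\sqrt N\log^2N.
\]
Since $\gamma_j^2\le\min\{1,C(T_j-T_j')^2\}$, the lemma follows from
\eqref{ito}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In both settings $D(T)\le CN^{-1}\log N$, by \eqref{boot}. Let
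$\ell=\lceil N^{3/4}\rceil$ and write $\nu_j=\nu_j(T)$.

We first compare neighboring labels. For the shifted profile $T_j'=T_{j+1}$,
uniqueness of the steady state gives $\nu_j(T')=\nu_{j+1}$. Apply Lemma
\ref{lem:couple} to a full period. Each gap occurs in $n$ of the vectors, so
$\sum_j\dist(\nu_j,\nu_{j+1})^2\le CnD(T)$. By the triangle and Schwarz
inequalities,
\begin{equation}\label{near}
 \dist(\nu_i,\nu_j)^2\le Cn\ell D(T),\qquad i\le j<i+\ell.
\end{equation}

Next take the constant profile $T'\equiv T_i$ and $I=\{i,\dots,i+2\ell-1\}$.
Then $\sum_{j\in I}(T_j-T_i)^2\le4\ell^2D(T)$. Since $n\le\ell$, Lemma
\ref{lem:couple} gives
\begin{equation}\label{average}
 \frac1\ell\sum_{j=i}^{i+\ell-1}\dist\big(\nu_j,\nu^{1/T_i}\big)^2
 \le Cn\Big(\ell D(T)+\frac{\sqrt N\log^2N}\ell\Big).
\end{equation}
The right sides of \eqref{near} and \eqref{average} are both at most
$CnN^{-1/4}\log^2N$. We choose a label $j$ whose term in \eqref{average} does
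not exceed the average, and conclude by the triangle inequality.
\end{proof}

\end{document}
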